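\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problems}[theorem]{Problems}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\ba}{\mathbf a}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\vge}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Failure of unique continuation for every $p\neq2$]{Unique continuation fails for $p$-Schr\"odinger operators with smooth coefficients for every $p\neq 2$}
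\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$, $p\neq2$, and $n\geq4$. We construct a smooth Riemannian metric on the unit ball of $\R^n$, arbitrarily close to the Euclidean one, and a nontrivial $p$-harmonic function which vanishes on half of the ball. We obtain the same for the Euclidean $p$-Laplacian with an arbitrarily small smooth potential. In particular, a nontrivial Hardy weight built from a positive solution by the supersolution construction may vanish on an open set. The construction rests on entire $p$-harmonic functions whose rate of exponential decay increases.

\medskip
\noindent 2020 {\em Mathematics Subject Classification.} Primary 35B60; Secondary 35J92, 35A23.\\[1mm]
\noindent {\em Keywords:} Hardy weight, heteroclinic orbit, $p$-Laplacian, unique continuation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

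The optimal Hardy weights of \cite{DFP,DP,V} are built from the logarithmic gradient of a positive solution, and they vanish at its critical points. Das, Keller and Pinchover \cite{DKP} recently removed these zeros by using Green potentials of strictly positive charges. This leaves the question of how large the zero set can be where there is no charge. For $p=2$ and smooth coefficients it has empty interior, by unique continuation. For $p\neq2$ and in dimensions higher than two, the validity of unique continuation is a long-standing open problem \cite{Al,GM}.

We show that for equations with smooth coefficients the answer is negative for every $p\neq2$ and in every dimension $n\geq4$. The coefficients can be taken arbitrarily close to those of the Euclidean $p$-Laplacian. Our method does not decide the Euclidean $p$-Laplace equation itself, and it does not cover $n=3$.

\section{Setting}

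Let $1<p<\infty$ and let $\Omega\subset\R^n$ be a domain. For a smooth, symmetric, positive definite matrix $A$ and a smooth real function $V$ on $\Omega$, we consider the {\em $p$-Schr\"odinger operator}
\[
Q'_{A,V}(u):=-\diver\big(|\nabla u|_A^{p-2}A\nabla u\big)+V|u|^{p-2}u,\qquad |\xi|_A^2:=A\xi\cdot\xi .
\]
Solutions are weak solutions in $W^{1,p}_{\mathrm{loc}}(\Omega)$. If $\det A=1$, then $-Q'_{A,0}$ is the $p$-Laplacian of the Riemannian metric $A^{-1}$.

\begin{definition}
The operator $Q'_{A,V}$ has the {\em unique continuation property} in $\Omega$ if the only solution of $Q'_{A,V}(u)=0$ in $\Omega$ which vanishes on a nonempty open set is $u=0$.
\end{definition}

For $p=2$ this property holds as soon as $A$ is Lipschitz and $V$ is bounded \cite{AKS}. Pli\'s \cite{Pl} and Miller \cite{Mi} showed that H\"older continuous leading coefficients do not suffice if $n\geq3$. For $p\ne2$, positive results are available in the plane, see \cite{BI,Ma} for the $p$-Laplacian and \cite{GK} for variable coefficients. Lower order terms were treated recently by Mercuri.

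\begin{theorem}[\cite{Me}]
Let $n=2$, $1<p<\infty$, and let $V$ be bounded. Then $Q'_{I,V}$ has the unique continuation property.
\end{theorem}

For $n\geq3$, Martio \cite{Mar} gave counterexamples for equations of $n$-Laplace type with nonsmooth coefficients. Conditional positive results, based on frequency functions, are found in \cite{GM}; see also \cite{Zh}. This leads to the following question, cf.\ \cite[Problem~1.1]{Al}.

\medskip
\begin{quote}{\em Do smooth coefficients imply unique continuation when $p\neq2$?}\end{quote}
\medskip

Our main result is proved in Section~\ref{sec_constr}.

\begin{theorem}\label{main}
Let $1<p<\infty$, $p\neq2$, $n\geq4$, $k\in\mathbb N$ and $\vge>0$. Let $\Omega$ be the unit ball of $\R^n$.
\begin{enumerate}
\item[(a)] There are a symmetric positive definite $A\in C^\infty(\overline\Omega,\R^{n\times n})$ with $\det A=1$ and $\|A-I\|_{C^k}<\vge$, and a solution $u\in C^1(\overline\Omega)$ of $Q'_{A,0}(u)=0$ in $\Omega$, such that
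\begin{equation}\label{vanish}
u\not\equiv0,\qquad u=0\ \text{ in }\ \Omega\cap\{x_n\geq0\}.
\end{equation}
\item[(b)] There are $V\in C^\infty(\overline\Omega)$ with $\|V\|_{C^k}<\vge$ and a solution $u\in C^1(\overline\Omega)$ of $Q'_{I,V}(u)=0$ in $\Omega$ which satisfies \eqref{vanish}.
\end{enumerate}
\end{theorem}

Thus, for $n\geq4$, smooth coefficients imply unique continuation if and only if $p=2$.

\begin{remark}
(a) As in \cite{Pl,Mi}, the solution is a sequence of decaying waves of growing frequency which oscillate in alternating directions. In those works rough coefficients force the passage from one wave to the next. Here the nonlinearity has to do so, and the coefficients only absorb errors smaller than every power of the wavelength.

(b) Several other ideas are borrowed. The basic wave is due to Wolff \cite{Wo}. Treating an elliptic equation on a cylinder as a dynamical system goes back to Kirchg\"assner and Mielke \cite{Ki,Mie}. Our envelope equation and our modulated waves are in the spirit of \cite{NW} and \cite{Wh}, and gaining length by iterated corrugations is Nash's idea \cite{Na}.
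\end{remark}

The paper is organized as follows. Section~\ref{sec_prelim} collects preliminaries. In Section~\ref{sec_fronts} we find two periodic waves with the same main frequency and different decay rates, and exact solutions connecting them in both directions. This is the only place where $p\neq2$ is used. In Section~\ref{sec_mod} we switch repeatedly between the two waves, and so steer a wave along any nearly conformal orthogonal net. In Section~\ref{sec_exch} we pass from a wave to an arbitrary wave of much lower frequency. In Section~\ref{sec_constr} we do this on a highly corrugated hypersurface. Flattening the corrugation then gains more frequency than was lost, and the theorem follows. Section~\ref{sec_appl} contains consequences and open questions.

\medskip

The letters $C,c$ denote positive constants whose values may vary. We write
\[
\ba(\xi):=|\xi|^{p-2}\xi,\qquad \Delta_pu:=\diver\ba(\nabla u),\qquad \cN(u):=|\nabla u|^{2-p}\Delta_pu,
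\]
also for Riemannian metrics. Where $\nabla u\neq0$, the operator $\cN$ is smooth, uniformly elliptic, odd and homogeneous of degree one. From now on $p\neq 2$ is fixed.

\section{Preliminaries}\label{sec_prelim}

\begin{lemma}\label{lem_reg}
Let $u,v$ be $p$-harmonic in the unit ball for a smooth metric, with $v$ smooth and $|\nabla v|\geq c$. If $\|u-v\|_\infty$ is small enough, then
\[
\|u-v\|_{C^k(B_{1/2})}\leq C_k\|u-v\|_\infty\qquad\text{for all }k.
\]
The constants depend only on $c$ and on bounds for $\nabla v$, the metric and their derivatives. The same holds in a half ball if $u=v$ on its flat side.
\end{lemma}

\begin{proof}
The $C^{1,\alpha}$-estimates of \cite{To,Li} and interpolation show that $\nabla(u-v)$ is small in $B_{3/4}$. There the equations for $u$ and $u-v$ are uniformly elliptic, and Schauder estimates apply.
\end{proof}

Next, we recall the classical Carleman estimate, see \cite[Chapter~VIII]{Ho}. The version for a slab follows from the local one by a partition of unity.

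\begin{lemma}[Carleman estimate]\label{lem_carl}
Let $B$ be a symmetric, bounded, Lipschitz and uniformly positive definite matrix on $\R^3\times(-1,2)$, and denote the last variable by $t$. There are $\beta,C,K_0>0$, depending only on the bounds for $B$, such that for all $K\geq K_0$ and $v\in C_c^\infty(\R^3\times(-1,2))$,
\[
\int\big(K^3v^2+K|\nabla v|^2\big)e^{2Ke^{-\beta t}}\leq C\int|\diver(B\nabla v)|^2e^{2Ke^{-\beta t}} .
\]
\end{lemma}

We turn to Wolff's wave. Points of $\R^4$ are written as $(x,y,t)$ with $y\in\R^2$. Define $\omega=\omega(x)$, $\rho$ and $F$ by
\[
m(\omega):=\frac{1+(p-2)\sin^2\omega}{p-1},\quad x=\int_0^\omega m,\quad \rho:=e^{\frac{(p-2)\sin^2\omega}{2(p-1)}},\quad F(x):=\rho\cos\omega .
\]
Then $F$ is even, $F'=-\rho\sin\omega$, and $F(x+L)=-F(x)$ for $L:=\pi p/(2p-2)$.

\begin{lemma}\label{lem_wolff}
The function $u_0:=e^{-t}F(x)$ is $p$-harmonic, and $|\nabla u_0|=e^r$ with $r:=\log\rho-t$. In the coordinates $(r,\omega,y)$,
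\begin{equation}\label{lin}
D\cN(u_0)(e^rv)=\frac{e^r}{m}\Big(v_{rr}+pv_r+(p-1)(v_{\omega\omega}+v)+m\Delta_yv\Big).
\end{equation}
\end{lemma}

\begin{proof}
The equation $\cN(u_0)=0$ reads
\[
(1+(p-2)\sin^2\omega)F''=-(p-1+(p-2)\sin^2\omega)F,
\]
and this follows from $\omega'=1/m$. The linearization is $e^{(2-p)r}\diver(e^{(p-2)r}M\nabla\,\cdot\,)$, where $M=I+(p-2)\nu\otimes\nu$ and $\nu=\nabla u_0/|\nabla u_0|$. We compute
\[
M\nabla r\cdot\nabla r=\frac1m,\quad M\nabla r\cdot\nabla\omega=0,\quad M\nabla\omega\cdot\nabla\omega=\frac{p-1}m,\quad \dd x\dd t=m\dd r\dd\omega .
\]
Hence the linearization equals $m^{-1}(\partial_r^2+(p-2)\partial_r+(p-1)\partial_\omega^2)+\Delta_y$, which gives \eqref{lin}.
\end{proof}

\section{Fronts between two decay rates}\label{sec_fronts}

We add to $u_0$ two weak waves with phases $\psi_i=\xi_ix+\eta_i\cdot y$, where $\eta_1,\eta_2\in\R^2$ are linearly independent. A {\em profile} is a function $U(\Theta,t)$ of $\Theta=(x,\psi_1,\psi_2)$ and $t$ which is $2\pi$-periodic in $\psi_1,\psi_2$ and changes sign under $x\mapsto x+L$. The words even and odd refer to $\Theta\mapsto-\Theta$.

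Given a profile $U$, a rate $\Lambda(t)$ and phase velocities $\beta(t)=(\beta_0,\beta_1,\beta_2)$, let
\begin{equation}\label{ansatz}
u=e^{-\int\Lambda}\,U\Big((x,\ \xi_1x+\eta_1\cdot y,\ \xi_2x+\eta_2\cdot y)+\textstyle\int\beta,\ t\Big).
\end{equation}
Then $e^{\int\Lambda}\cN(u)$ is the value, at the same argument, of a profile $\cP_\varpi(U,\Lambda,\beta)$. The differential operator $\cP_\varpi$ is elliptic in $U$ and commutes with translations of $(\Theta,t)$ and with the reflection $(\Theta,\beta)\mapsto(-\Theta,-\beta)$. It depends only on
\[
\varpi:=(\xi_1,\xi_2,q_1,q_2,g),\qquad q_i:=|\eta_i|^2,\quad g:=\eta_1\cdot\eta_2 .
\]
We write $\|\cdot\|_k$ for the supremum of the $H^k$-norms over unit intervals in $t$.

\begin{definition}
A solution $X=(U,\Lambda,0)$ of $\cP_\varpi(X)=0$ with even $U$ is {\em regular} if $D\cP_\varpi(X)$, taken in all three arguments, has a right inverse $\mathcal R$ with the following property for some $\nu>0$. For all $k\geq3$ and all smooth $\chi(t)$ with $|\chi'|\leq\nu$ and bounded higher derivatives,
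\[
\|e^\chi\mathcal Rf\|_k\leq C\|e^\chi f\|_k,
\]
where $C$ depends on $\chi$ only through these bounds.
\end{definition}

By symmetry we may assume that $\mathcal Rf$ has the form $(\text{even},\ast,0)$ for even $f$, and $(\text{odd},0,\ast)$ for odd $f$.

\begin{proposition}\label{pro_fronts}
There are parameters $\varpi^{12},\varpi^{21}$, which differ only in $g$, with the following properties.
\begin{enumerate}
\item[(a)] For $i=1,2$ and $\varpi$ near $\varpi^{12}$ or $\varpi^{21}$, there is a solution $X_i=(U_i,\lambda_i,0)$ which depends only on $(x,\psi_i)$ and $(\xi_i,q_i)$. It is regular within the class of functions of $(x,\psi_i,t)$, and $\lambda_1\neq\lambda_2$.
\item[(b)] For $\{i,k\}=\{1,2\}$ and $\varpi$ near $\varpi^{ik}$, there is a regular solution $X_{ik}$ which tends to $X_i$ as $t\to-\infty$ and to $X_k$ as $t\to\infty$.
\end{enumerate}
These solutions and their right inverses are smooth in $\varpi$, and the convergence is exponential with all derivatives. All rates lie in $[3/4,5/4]$, and the functions \eqref{ansatz} satisfy $|\nabla u|\geq ce^{-\int\Lambda}$.
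\end{proposition}

\begin{proof}
{\em Step 1: the envelope equation.} Let $\alpha>0$ be small. In Steps 1--3 we measure $\eta_i$ in units of $\alpha$, and $\xi_i$ and $\partial_t$ in units of $\alpha^2/(2p-2)$. Write
\begin{equation}\label{slow}
u=e^{-t+\varphi}(F+\alpha^2Z)(x+\vartheta,\psi,t),\qquad \varphi+\ii\vartheta=\frac{\Phi(\psi,t)}{p-1},
\end{equation}
where $\Phi$ and $Z$ depend on the slow time, and $Z$ is orthogonal in $x$ to $F$ and $F'$. Then $\alpha^{-2}\cN(u)=0$ is an equation for $(\Phi,Z)$ which is smooth in $\alpha^2$. We claim that for $\alpha=0$ it determines $Z$ in terms of $\Phi$, subject to the solvability condition
\begin{equation}\label{env}
\Phi_t-\ii\Phi_x=\nabla_y\Phi\cdot\nabla_y\Phi+\Delta_y\Phi+\mu\Delta_y\overline\Phi,\qquad\mu:=\frac{2-p}{2p}.
\end{equation}
Here $\partial_x$ and $\nabla_y$ act through $\psi$. Note that $0<|\mu|<1/2$.

To see this, use the original variables and put $\phi=\varphi+\ii\vartheta$. By \eqref{lin}, solvability for $Z$ means that the remaining terms, multiplied by $me^{-r}$, have zero $\omega$-average against $2e^{-\ii\omega}$. The terms linear in $\phi$ come from $v=\re(\phi e^{\ii\omega})$. The average of $m$ is $p/(2p-2)$, and that of $me^{-2\ii\omega}$ is $\mu p/(2p-2)$. Moreover, $(\overline\phi_{\omega\omega}-2\ii\overline\phi_\omega)e^{-2\ii\omega}$ is a total derivative. So, to leading order, the linear terms contribute
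\[
\frac p2\Big(-2\phi_t+2\ii\phi_x+\frac1{p-1}(\Delta_y\phi+\mu\Delta_y\overline\phi)\Big).
\]
The terms with second derivatives of $\phi$ are linear up to $O(\alpha^4)$. The other terms depend on the derivatives of $\phi$ only through the Gram matrix of $\nabla(\varphi-t)$ and $\nabla(x+\vartheta)$, and vanish if this matrix is scalar. The matrix is $I+O(\alpha^2)$, and its trace-free part is represented by
\[
\nabla(\ii x-t+\phi)\cdot\nabla(\ii x-t+\phi)=-2\phi_t+2\ii\phi_x+\nabla_y\phi\cdot\nabla_y\phi+O(\alpha^4).
\]
So the nonlinear term is obtained by adding $\nabla_y\phi\cdot\nabla_y\phi$ to $-2\phi_t+2\ii\phi_x$. Rescaling gives \eqref{env}.

\medskip
{\em Step 2: the spectrum.} Let $\psi=\xi x+\eta\cdot y$ and $q=|\eta|^2$. For $\Phi=v_1e^{\ii\psi}+v_2e^{-\ii\psi}$ with $v=(v_1,v_2)\in\R^2$, the linear part of \eqref{env} is
\[
v'=-Nv,\qquad N=\begin{pmatrix}q+\xi&\mu q\\ \mu q&q-\xi\end{pmatrix}.
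\]
Let $\varsigma:=\sqrt{1-\mu^2}$ and $\theta:=\mu/(1+\varsigma)$. The matrix $N$ is singular exactly when $|\xi|=\varsigma q$. For $\xi=-\varsigma q\neq0$ its kernel is spanned by $(1,-\theta)$, and the zero eigenvalue has nonzero derivative in $\xi$. We take
\[
q_1=1,\qquad q_2=3,\qquad g\in(-\sqrt3,\sqrt3)\ \text{ irrational},\qquad\xi_i\ \text{near}\ -\varsigma q_i .
\]
For $\xi_i=-\varsigma q_i$, the matrix belonging to $n_1\psi_1+n_2\psi_2$, $\mathbf n\in\Z^2$, is singular if and only if $n_1^2+3n_2^2+2gn_1n_2=|n_1+3n_2|$, that is, if and only if $|\mathbf n|\leq1$.

Let $\cL=\cL(\partial_t)$ be the linearization of $U\mapsto\cP_\varpi(U,1,0)$ at $F$. By \eqref{lin}, on the Fourier mode $e^{\ii\mathbf n\cdot\psi}$ the symbol $\cL(\zeta)$ is equivalent, in the original units, to $\zeta^2-p\zeta-H_{\mathbf n}$. Here
\[
H_{\mathbf n}=-(p-1)(\partial_\omega^2+1)+|n_1\eta_1+n_2\eta_2|^2m(\omega)
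\]
is self-adjoint on the functions with $v(\omega+\pi)=-e^{\ii L\mathbf n\cdot\xi}v(\omega)$. We have $H_{\mathbf n}\geq\alpha^2(c|\mathbf n|^2-C|\mathbf n|)>0$ for large $|\mathbf n|$. For each of the finitely many other $\mathbf n$, exactly two eigenvalues tend to zero with $\alpha$. By Step~1, after division by $p\alpha^2/(2p-2)$ they tend to the eigenvalues of $N$.

Hence, for small $\alpha$, there are $\xi_i^0$, independent of $g$, such that for $\xi=\xi^0$ the operator $H_{\mathbf n}$ is singular exactly for $|\mathbf n|\leq1$. Then $\cL(\zeta)^{-1}$ is holomorphic in a strip around the imaginary axis, except for a simple pole at $0$. The real kernel of $\cL(0)$ is spanned by $F$, $F'$ and the real and imaginary parts of two functions $e_i=\tilde e_i(x)e^{\ii\psi_i}$. We normalize $e_i$ so that $\re e_i$ is even and corresponds, as $\alpha\to0$, to $\Phi=e^{\ii\psi_i}-\theta e^{-\ii\psi_i}$.

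\medskip
{\em Step 3: the amplitude equations.} For $\xi=\xi^0$ we solve $\cP_\varpi=0$ by formal power series in real amplitudes $b_1,b_2$,
\[
U=F+\sum_ib_i\re e_i+\cdots,\quad\Lambda=1+\sum_ic_ib_i^2+\cdots,\quad b_i'=b_i\sum_kc_{ik}b_k^2+\cdots .
\]
The $c_i$ and $c_{ik}$ are determined by the solvability conditions of orders two and three, and near-identity changes of $b$ do not affect them. We may therefore compute them from \eqref{slow}. Only finitely many Fourier modes take part, so by Steps 1 and 2 the rescaled coefficients converge, as $\alpha\to0$, to those of \eqref{env}. We now compute the latter.

Let $\Phi_i=b_i(e^{\ii\psi_i}-\theta e^{-\ii\psi_i})$ and $s=q_1+q_2$. The mean of $\nabla_y\Phi_i\cdot\nabla_y\Phi_i$ is $-2\theta q_ib_i^2$. So $c_1/q_1=c_2/q_2\neq0$. For $\xi=-\varsigma l$ we have
\[
\Gamma(q,l):=(1,1)\,N^{-1}(1,\theta^2)^{\mathsf T}=\frac{1+\theta^2}{1+\mu}\cdot\frac{q+l+\mu l}{q^2-l^2}.
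\]
For $i\neq k$, the term $2\nabla_y\Phi_i\cdot\nabla_y\Phi_k$ has the coefficient vector $-2gb_ib_k(1,\theta^2)$ at the phase $\psi_i+\psi_k$, and $-2g\theta b_ib_k(1,1)$ at $\psi_i-\psi_k$. Applying $N^{-1}$ gives second order terms with coefficient vectors $v^+$ and $v^-$. Their interaction with $\Phi_k$, projected onto $(1,-\theta)$, contributes to $b_i'$ the amount
\[
\frac{2b_k}{1+\theta^2}\Big(-\theta(g+q_k)(v^+_1+v^+_2)+(q_k-g)(v^-_1+\theta^2v^-_2)\Big).
\]
The phase $2\psi_i$ is treated like $\psi_i+\psi_k$, with half the source. Therefore
\begin{align*}
c_{ik}&=\frac{4g\theta}{1+\theta^2}\Big((g+q_k)\Gamma(s+2g,s)-(q_k-g)\Gamma(s-2g,q_i-q_k)\Big),\\
c_{ii}&=\frac{4\theta q_i^2}{1+\theta^2}\,\Gamma(4q_i,2q_i).
\end{align*}
In other words, $c_{ik}=\frac{2\theta}{1+\mu}q_ka_{ik}$ with $a_{ik}=1+\frac\mu2B_{ik}$ and
\[
B_{ii}=\frac23,\qquad B_{ik}=\frac1{q_k}\Big(\frac{s(g+q_k)}{s+g}-\frac{g(q_i-q_k)}{q_i-g}\Big)\quad(i\neq k).
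\]
These numbers do not depend on $p$. We find
\begin{align*}
B_{12}=\tfrac{58}{91}&<\tfrac23<\tfrac{46}{65}=B_{21}&&\text{for }g=-\tfrac34,\\
B_{21}=\tfrac{878}{1353}&<\tfrac23<13<B_{12}&&\text{for }g=\tfrac{19}{20}.
\end{align*}
Fix two irrational values of $g$ close to these, and let $a_0:=1+\mu/3$. Since $\mu\neq0$, one of them gives $a_{12}<a_0<a_{21}$ and the other gives $a_{21}<a_0<a_{12}$.

Consider the planar system
\begin{equation}\label{LV}
b_i'=b_i\Big(r_i+\sum_kc_{ik}b_k^2\Big),\qquad i=1,2,
\end{equation}
first with $r_1=r_2=-2\theta a_0/(1+\mu)$. Put $z_i=q_ib_i^2$. After a linear change of time, which is independent of $g$ and may reverse its direction, the system becomes
\[
z_i'=z_i(a_0-a_0z_i-a_{ik}z_k),\qquad\{i,k\}=\{1,2\}.
\]
Suppose that $a_{ik}<a_0<a_{ki}$. Then $(z_i,z_k)=(0,1)$ is a hyperbolic saddle and $(1,0)$ is a hyperbolic sink. The orbit which leaves the saddle into the open quadrant is bounded and stays away from the origin. Along it,
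\[
(\log z_i/z_k)'=(a_0-a_{ik})z_k+(a_{ki}-a_0)z_i\geq c>0,
\]
so it converges to the sink. Thus our two values of $g$ give connections in opposite directions between the same two equilibria.

Such connections persist under small perturbations. We change $r_2$ slightly, so that $\sum c_ib_i^2$ takes different values at the two equilibria. Then we fix $\alpha$ so small that all this remains true for the actual coefficients, and we return to the original units.

\medskip
{\em Step 4: exact solutions.} Take $\cL$ at $\xi=\xi^0$, and write the residue of $\cL(\zeta)^{-1}$ as
\[
\Pi f=-l(f)F+l_0(f)F'+\sum_i\re(l_i(f)e_i).
\]
Let $S$ be convolution in $t$ with a Gaussian of mass one. The symbol of $\mathcal K:=\cL^{-1}-\partial_t^{-1}S^2\Pi$ is holomorphic in a strip. So, by ellipticity, $\mathcal K$ gains two derivatives in Sobolev spaces with small exponential weights. In particular, it is exponentially localized in $t$ and $\|\mathcal Kf\|_{k+2}\leq C_k\|f\|_k$. Define the remainder $f=f(w,\sigma,\beta,\varpi)$ by
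\[
\cP_\varpi(F+w,1+\sigma,\beta)=\cL\Big(w-F\textstyle\int\sigma+F'\int\beta_0\Big)-f .
\]
Then $\cP_\varpi=0$ holds provided that, for some $b\colon\R\to\mathbb C^2$,
\begin{gather}
w=\sum_i\re\big((Sb_i)e_i\big)+\mathcal Kf,\qquad\sigma=S^2l(f),\qquad\beta_0=S^2l_0(f),\label{LS1}\\
b_i'=Sl_i(f).\label{LS2}
\end{gather}
For small $b,\beta_1,\beta_2$ and $\xi-\xi^0$, the contraction principle in the norm $\|\cdot\|_5$ solves \eqref{LS1} for $(w,\sigma,\beta_0)$, smoothly in the data.

The right-hand side of \eqref{LS2} is then equivariant under independent rotations of $b_1,b_2$, so it has no terms of even degree in $b$. Its Taylor coefficients are translation invariant, exponentially localized multilinear operators. On constant $b$ they agree, up to degree three, with those of Step~3. By Step~2 we can choose $\xi_i-\xi_i^0=O(\epsilon^2)$ so that the linear coefficient is $\epsilon^2r_i$. Substitute $b_i=\epsilon\hat b_i(\epsilon^2t)$ and $\beta_i=\epsilon^2S[\hat\beta_i(\epsilon^2\cdot)]$. Freezing these slowly varying arguments costs a factor $\epsilon^2$, and \eqref{LS2} becomes
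\begin{equation}\label{red}
\hat b_i'=\hat b_i\Big(r_i+\sum_kc_{ik}|\hat b_k|^2-\ii\hat\beta_i\Big)+O(\epsilon^2).
\end{equation}
The remainder and its Fr\'echet derivative are $O(\epsilon^2)$ as maps from bounded subsets of $C^1(\R)$ to $C^0(\R)$. The same holds in the spaces of functions which approach limits at $\pm\infty$ at a fixed small exponential rate, since products and localized operators preserve these spaces.

Take $\hat\beta=0$ and $\hat b$ real, so that $w$ is even and $\beta_0=0$. Along a connection from Step~3, the variational equation of \eqref{LV} is hyperbolic at both ends, with a source at $-\infty$ or a sink at $+\infty$. Hence it has a right inverse with an exponentially decaying kernel. For small $\epsilon$, the implicit function theorem yields solutions of \eqref{red} which converge exponentially at both ends. We fix such an $\epsilon$; this defines $\varpi^{ik}$ and $X_{ik}$. The same argument gives smooth dependence on $\varpi$, and elliptic regularity gives smoothness in $(\Theta,t)$.

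The limits are the unique constant solutions near the two equilibria. By symmetry, one of their components vanishes. So the limit $X_i$ depends only on $(x,\psi_i)$, and on such functions \eqref{LS1}--\eqref{LS2} involve only $(\xi_i,q_i)$. Moreover, $\lambda_i=1+\epsilon^2c_i\hat b_i^2+O(\epsilon^4)$, so $\lambda_1\neq\lambda_2$. The bounds for the rates and for $\nabla u$ hold because the solutions are close to $(F,1,0)$.

\medskip
{\em Step 5: regularity.} Linearize \eqref{LS1}--\eqref{LS2} and add a source to $f$. By perturbation, it suffices to find an exponentially localized right inverse for the linearization of \eqref{red} at $\epsilon=0$. For real variations this was done above. An imaginary variation $\ii v_i$ gives the operator
\[
(v_i,\hat\beta_i)\mapsto v_i'-(\hat b_i'/\hat b_i)v_i+\hat b_i\hat\beta_i .
\]
At one end, $\hat b_i\to0$ and $\hat b_i'/\hat b_i$ has a nonzero limit. Away from this end, $\hat b_i$ is bounded below. So for a constant $M$ of suitable sign and large modulus, $\hat b_i'/\hat b_i-M\hat b_i^2$ is bounded away from zero on $\R$. The choice $\hat\beta_i=M\hat b_iv_i$ gives the required inverse. The same argument applies to $X_i$. The estimates for $k>3$ follow from elliptic regularity, since the variations of $\sigma$ and $\beta$ lie in the range of $S$.
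\end{proof}

\section{Modulated waves}\label{sec_mod}

From now on all objects depend on a large integer $j$, and $h=h_j:=2^{-j}\pi/L$. We write $f=O^*(h^a)$ if $f$ and each of its derivatives are $O(h^{a-\delta})$ for every $\delta>0$. We call $f$ {\em negligible} if this holds for all $a$. Let $\T^3=(\R/2\pi\Z)^3$ and $\lambda:=(\lambda_1+\lambda_2)/2$, evaluated at $\varpi^{12}$.

\begin{proposition}\label{pro_mod}
There is $\vge_0>0$ with the following property. Consider metrics
\[
H_0^2\dd\tau^2+H_1^2\dd z_1^2+H_2^2\dd z_2^2+\dd z_3^2\qquad\text{on }\ \R\times\T^3,
\]
where the $H_i$ are independent of $z_3$, $H_i^{\pm1}=O^*(1)$, and
\begin{equation}\label{slack}
\Big|\frac{H_0}{H_1}-1\Big|\leq\vge_0,\qquad\Big|\frac{H_i(\tau,z)}{H_i(\tau,0)}-1\Big|\leq\vge_0 .
\end{equation}
Let $\tau_-<\tau_+$ with $(\tau_+-\tau_-)^{\pm1}=O^*(1)$. Then, for large $j$, there are smooth functions $u$ and $E>0$ on $\{\tau_--hj^3\leq\tau\leq\tau_++hj^3\}$ such that:
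\begin{enumerate}
\item[(a)] $E$ is independent of $z_3$, $E=e^{-\lambda\tau/h}$ for $\tau=\tau_\pm$, and
\[
1/2\leq-h\partial_\tau\log E\leq2,\qquad|\partial_z\log E|\leq h^{-1/2};
\]
\item[(b)] $|\nabla u|\geq cE/(hH_1)$ and $|\nabla^ku|\leq C_kE/(hH_1)^k$ for all $k\geq0$;
\item[(c)] $|\nabla^k\cN(u)|\leq C_{k,M}h^ME$ for all $k$ and $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $O^*$ refers to derivatives in $(\Theta,t,z)$, where $t=\tau/h$. Put $H=H_0/H_1$.

\medskip
{\em The ansatz.} Cut $[\tau_-/h,\tau_+/h]$ into cells of equal length $\ell\in[j^3,2j^3]$, and add one cell at each end. Each cell will contain a front $X_{12}$ at relative position $1/4$ and a front $X_{21}$ near relative position $3/4$. Number the intervals between consecutive fronts by $n$. Their types $i(n)\in\{1,2\}$ alternate.

Choose vectors $\eta_n\in\R^2$ successively, so that consecutive ones have the Gram matrix given by $\varpi^{12}$ or $\varpi^{21}$, according to the front between them. Choose $k_n\in\Z^3$ such that the local wave vector
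\[
hH_1\big(k_{n,1}/H_1,\ k_{n,2}/H_2,\ k_{n,3}\big)
\]
equals $(\xi_{i(n)},\eta_n)+O^*(h)$ at $z=0$ in the cells which meet the $n$-th interval. By \eqref{slack}, the local parameters $\varpi(t,z)$ formed from these vectors lie within $C\vge_0+o(1)$ of $\varpi^{12}$ or $\varpi^{21}$.

Let $X=(U,\Lambda,\beta)$ depend also on $z$, with one phase $\psi_n$ and one velocity $\beta_n$ for each $n$. Define $E$ and $\vartheta$ by
\[
\partial_t\log E=-H\Lambda,\qquad\partial_t\vartheta=H\beta,
\]
with $E=e^{-\lambda t}$ and $\vartheta=0$ at the left end, and put
\[
u=E\,U\big(z_1/h+\vartheta_0,\ (k_n\cdot z+\vartheta_n)_n,\ t,\ z\big).
\]
This is well defined for $z\in\T^3$ by the choice of $h$. By the chain rule, $(hH_1)^2\cN(u)/E$ is the value at the same argument of a profile $\cF(X)$. The operator $\cF$ is $\cP_{\varpi(t,z)}$ with $\partial_t$ replaced by $H^{-1}\partial_t$, plus terms which contain $h\partial_z$ or derivatives of the metric.

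\medskip
{\em The first approximation.} Within distance $j^2$ of a front located at $t_0(z)$, let $X^0$ be $X_{ik}$, taken with the local parameters at time $H(t-t_0)$. At distance more than $j^2+1$ from the fronts let $X^0=X_{i(n)}$, and interpolate by a cutoff in between. The position of the second front of each cell is determined by
\begin{equation}\label{cell}
\int_{\text{cell}}H\Lambda\dd t=\lambda\ell\qquad\text{for all }z .
\end{equation}
Indeed, at relative position $3/4$ the left-hand side is $(\lambda+O(\vge_0)+o(1))\ell$, and its derivative in the position is $\lambda_2-\lambda_1+O(\vge_0)+o(1)$. So, for small $\vge_0$, there is a solution, and its $z$-derivatives are $O^*(1)$. By \eqref{cell}, $\log E+\lambda t=O^*(1)$. Hence $\cF(X^0)=O^*(h)$.

\medskip
{\em The linear step.} Call a function {\em admissible} if it involves $\psi_n$ or $\beta_n$ only within distance $Cj^2$ of the $n$-th interval, where $C\geq3$. Let $\mathcal D$ be the linearization at $X^0$ of the principal part $\cP_{\varpi(t,z)}$ of $\cF$. We claim that for admissible $f=O^*(h^a)$ there is an admissible $Y=O^*(h^a)$, with a larger $C$, such that
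\[
\mathcal DY=f+O^*(h^{a+1})
\]
and such that adding $Y$ preserves \eqref{cell}. If $f$ is even, then $Y$ has no $\beta$-component.

Split $f$ by cutoffs in $t$ into pieces supported within distance $Cj^2+1$ of a front, and pieces at distance at least $Cj^2$ from all fronts. For each $z$, apply the right inverse at $X_{ik}$ to the former and the one at $X_i$ to the latter. In doing so we freeze the parameters in $t$, which causes a relative error $O^*(h)$. The results decay exponentially away from the supports. We cut them off at distance $j^2$, with a negligible error.

Finally, $\partial_tX_{21}$ is an even, exponentially localized element of the kernel of $D\cP_\varpi(X_{21})$. Its $\Lambda$-component has integral $\lambda_1-\lambda_2\neq0$. Adding a cut-off multiple of it in each cell restores \eqref{cell}. This proves the claim.

\medskip
{\em The iteration.} Let $X=X^0+O^*(h)$ be admissible and satisfy \eqref{cell}, and let $\cF(X)=O^*(h^a)$ with $a\geq1$. Add a correction $Y=O^*(h^a)$ as above. By \eqref{cell}, $h\partial_z\log E$ changes by $O^*(h^{a+1})$. The whole $t$-interval has length $O^*(h^{-1})$, so $h\partial_z\vartheta$ changes by $O^*(h^a)$, while $h^2\partial_z^2\vartheta$ and $h\partial_z\partial_t\vartheta$ change by $O^*(h^{a+1})$.

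The term $h\partial_z\vartheta$ enters $\cF$ as a change of the tangential wave vectors. Such a change respects the symmetry $\Theta\mapsto-\Theta$, and the profile of $X^0$ is even. Therefore
\[
\cF(X+Y)=\cF(X)+\mathcal DY+f_Y+O^*(h^{a+1}),
\]
where $f_Y=O^*(h^a)$ is even and admissible, and vanishes if $Y$ has no $\beta$-component. We first remove the odd part of $\cF(X)$, and then the even error which is left. This improves $a$ to $a+1$.

We carry out $M(j)$ such steps, where $M(j)\to\infty$ so slowly that for all $a\leq M(j)$ the $a$-th correction and the $a$-th error are at most $h^{a-1/2}$ in $C^{M(j)}$. This gives (c). Assertions (a) and (b) follow from \eqref{cell} and Proposition~\ref{pro_fronts}.
\end{proof}

\section{Passing to a wave of lower frequency}\label{sec_exch}

In this section we work on $\{(x',t)\in\R^3\times\R:|t|\leq2\}$ with a metric $\dd t^2+g_t$ which is close to the Euclidean one and has uniformly bounded derivatives. The metric and the functions are periodic in $x'$ with respect to a rectangular lattice with periods at least $1$, unless stated otherwise. No constant depends on the periods. We use parameters $T\to\infty$ and $\kappa\to0$ such that
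\begin{equation}\label{scales}
\log T=o(\log1/\kappa),\qquad\log1/\kappa=o(T),\qquad\text{and we set }\ d:=\kappa T .
\end{equation}

\begin{proposition}\label{pro_exch}
Let $E>0$ satisfy $E=1$ for $t=0$, and $-\kappa\partial_t\log E\geq1/3$, $\kappa|\nabla\log E|\leq3$ for $|t|\leq2d$. Let $u_1$ and $u_2$ be $p$-harmonic in $\{|t|\leq2d\}$ and $\{|t|\leq2\}$, respectively, and assume that for all $k\geq0$
\[
|\nabla u_1|\geq cE,\quad|\nabla^ku_1|\leq C_k\kappa^{1-k}E,\qquad|\nabla u_2|\geq c,\quad|\nabla^ku_2|\leq C_k .
\]
Then, for large $T$, there is a $p$-harmonic function $u$ in $\{-d<t<1\}$ with $|u|\leq e^{CT}$ and
\begin{align*}
|\nabla^k(u-u_1)|&\leq C_ke^{-cT}\kappa^{1-k}E&&\text{for }-3d/4\leq t\leq-d/2,\\
|\nabla^k(u-u_2)|&\leq C_ke^{-cT}&&\text{for }1/2\leq t\leq3/4 .
\end{align*}
\end{proposition}

The function $u$ may have critical points near $t=0$, so we do not linearize there. We solve a boundary value problem instead and adjust its data by a fixed point argument.

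For small $g\in C^{1,1/2}(\R^3)$, let $f_g$ be $p$-harmonic in $\{-d<t<1\}$ with $f_g=u_2+g$ for $t=-d$ and $f_g=u_2$ for $t=1$. The maximum principle, Schauder estimates and the contraction principle give $\|f_g-u_2\|_{C^{1,1/2}}\leq C\|g\|_{C^{1,1/2}}$. Put $\Psi:=\ba(\nabla f_g)$. Let $u_g$ be the $p$-harmonic function in the same slab with $u_g=u_2$ for $t=1$ and, for $t=-d$,
\[
u_g=u_1+f_g\ \text{ if }p>2,\qquad\ba(\nabla u_g)\cdot\partial_t=(\ba(\nabla u_1)+\Psi)\cdot\partial_t\ \text{ if }p<2 .
\]
It is the unique minimizer of a strictly convex functional over a period cell.

\begin{lemma}\label{lem_inner}
There is $c_0\in(0,1)$ such that, with $\delta:=\kappa^{c_0}$ and for all small $g$,
\[
|u_g-f_g|\leq\delta\ \text{ for }t\geq0,\qquad|u_g-u_1|\leq e^{-cT}\kappa E\ \text{ for }t\leq-d/4 .
\]
\end{lemma}

\begin{proof}
Let $d_0=C_0\kappa\log T$, with $C_0$ chosen below, and set
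\[
D:=\{-d<t<-d_0\},\qquad D':=\{-d_0<t<1\},\qquad\gamma:=E^{p-2}.
\]
The {\em Dirichlet face} of $D$ is the one where $\gamma$ is larger, that is, $t=-d$ if $p>2$ and $t=-d_0$ if $p<2$.

\medskip
{\em A linear estimate.} Measure lengths in units of $\kappa$, so that $D$ has thickness at most $T$. The matrix $B=D\ba(\nabla u_1)$ is comparable to $\gamma I$. Consider $\diver(B\nabla v+Y)=0$ in $D$, with $v=0$ on the Dirichlet face and $(B\nabla v+Y)\cdot\partial_t=0$ on the other face. We do not assume periodicity. We claim that there is a linear solution operator such that, with norms over unit balls,
\begin{equation}\label{linest}
\|Y\|_{C^{1/2}}\leq\max(\gamma,1)\ \Longrightarrow\ \|v\|_{C^{1,1/2}}\leq CT^4\max(1,1/\gamma).
\end{equation}
Since $\gamma$ decays exponentially away from the Dirichlet face, an integration by parts in $t$ gives the Hardy inequality $\int\gamma v^2\leq C\int\gamma|\partial_tv|^2$. Together with Harnack's inequality, it bounds the Green function by $G(x,\tilde x)\leq C/\gamma(\tilde x)$ for $|x-\tilde x|=1$. By the maximum principle and symmetry,
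\[
G(x,\tilde x)\leq C/\max(\gamma(x),\gamma(\tilde x))\qquad\text{for }|x-\tilde x|\geq1 .
\]
The same Hardy inequality gives Agmon's bound $G(x,\tilde x)\leq e^{CT-c|x-\tilde x|}$ in this range. The gradient of $G$ obeys the same bounds. Now split $Y$ into pieces supported in unit cubes. Near its own cube, each piece is handled by the energy estimate and Schauder theory. The cubes at distance more than $CT$ from a given point contribute $O(1)$ in total, and there are $O(T^4)$ others. This proves \eqref{linest}.

\medskip
{\em A comparison function.} We return to the original units. For $x_0'\in\R^3$ and small $\epsilon\in\R$ let $f=f_g+\epsilon\sqrt{1+|x'-x_0'|^2}$. We seek $v$ in $D$, vanishing on the Dirichlet face, such that
\[
J:=\ba(\nabla(u_1+f+v))-\ba(\nabla u_1)-\Psi
\]
is divergence free and has no flux through the other face. This is the linear problem above with $Y=B\nabla f-\Psi+O(\gamma|\nabla(f+v)|^2/E)$. In $D$,
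\[
\max(1,1/\gamma)/E=E^{-\min(1,p-1)}\leq T^{-10}
\]
if $C_0$ is large. So \eqref{linest} and the contraction principle give a solution with
\[
|v|/\kappa+|\nabla v|\leq CT^4\max(1,1/\gamma).
\]
In particular, $|J|\leq T^C$ if $p<2$. Let $\bar u=u_1+f+v$ in $D$, where it is $p$-harmonic. Extend $\bar u-f$ from $t=-d_0$ into $D'$ by cutting it off linearly over a length $\kappa$. Then $|\bar u-f|\leq\kappa T^C$ and $|\nabla\bar u|\leq T^C$ in $D'$, and $\bar u=f$ for $t\geq0$.

For $\epsilon=0$ the function $\bar u$ is periodic and satisfies the same condition as $u_g$ at $t=-d$. The comparison principle gives
\begin{equation}\label{cmp}
\sup_D|u_g-\bar u|\leq\sup_{D'}|u_g-\bar u|<\infty\qquad\text{if }\epsilon=0 .
\end{equation}

\medskip
{\em An energy inequality.} Let $\epsilon=\delta^{2p+4}$, and let $x_0'$ be the position of a point where $M:=\max_{\overline{D'}}(u_g-f_g)$ is attained. For $k\geq k_0:=\max(M-1,0)$ put
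\[
\varphi:=(u_g-\bar u-k)^+,\qquad A_k:=D'\cap\{\varphi>0\}.
\]
The function $\varphi$ has bounded support. It vanishes for $t=1$, and also for $t=-d$ if $p>2$. Moreover, $A_k\subset\{|x'-x_0'|\leq2/\epsilon\}$. In both cases the equations and boundary conditions give
\[
\int\ba(\nabla u_g)\cdot\nabla\varphi=\int\Psi\cdot\nabla\varphi+\int_{t<d}\ba(\nabla u_1)\cdot\nabla\varphi-\int_{t=d}\varphi\,\ba(\nabla u_1)\cdot\partial_t .
\]
The last term is at most $e^{-cT}\int_{D'}|\nabla\varphi|$ in modulus. If $p>2$, then $\int_DJ\cdot\nabla\varphi=0$. If $p<2$, then this integral does not change when $\varphi|_D$ is replaced by the reflection of $\varphi|_{D'}$ in $\{t=-d_0\}$. Also, $|\Psi-\ba(\nabla\bar u)|\leq C\epsilon$ for $t\geq0$. Hence
\[
\int_{D\cup D'}\big(\ba(\nabla u_g)-\ba(\nabla\bar u)\big)\cdot\nabla\varphi\leq T^C\int_{D'}(\epsilon+1_{\{t<d\}})|\nabla\varphi| .
\]
The integrand on the left is nonnegative. In $D'$ it is at least $T^{-C}\mathfrak m(|\nabla\varphi|)$, where $\mathfrak m(s):=\min(s^2,s^p)$. By Young's inequality,
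\[
\int_{A_k}\mathfrak m(|\nabla\varphi|)\leq T^C\big(\epsilon|A_k|+|A_k\cap\{t<d\}|\big).
\]
We have $s\leq\delta^2+\delta^{-2p}\mathfrak m(s)$ and $|A_k\cap\{t<d\}|\leq(Cd\epsilon^{-3})^{1/8}|A_k|^{7/8}$. For small $c_0$, it follows from \eqref{scales} that
\[
\int_{A_k}|\nabla\varphi|\leq3\delta^2\max\big(|A_k|,|A_k|^{7/8}\big).
\]

\medskip
{\em Conclusion.} By the Poincar\'e and Sobolev inequalities in $D'$, for $l>k$,
\[
(l-k)\max\big(|A_l|,|A_l|^{3/4}\big)\leq C\delta^2\max\big(|A_k|,|A_k|^{7/8}\big).
\]
As long as $|A_k|\geq1$, raising $k$ by $2C\delta^2$ halves $|A_k|$. So $|A_k|\leq1$ after $O(\log1/\delta)$ steps. From then on $|A_l|\leq(C\delta^2/(l-k))^{4/3}|A_k|^{7/6}$, and Stampacchia's iteration gives $|A_l|=0$ after a further increase by $O(\delta^2)$. At the maximum point we obtain
\[
M\leq k_0+\epsilon+\kappa T^C+C\delta^2\log(1/\delta)\leq k_0+\delta .
\]
Thus $k_0=0$ and $M\leq\delta$. The lower bound follows in the same way with $-\epsilon$.

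Finally, \eqref{cmp} gives $|u_g-u_1|\leq C\max(1,1/\gamma)$ in $D$. By \eqref{scales}, this is at most $e^{-cT}\kappa E$ for $t\leq-d/4$.
\end{proof}

\begin{lemma}\label{lem_outer}
Let $B$ be periodic and as in Lemma~\ref{lem_carl}, and let $0\leq\varrho\leq1/8$. For a continuous function $\phi$ on $\R^3$, let $\cH\phi$ solve $\diver(B\nabla w)=0$ in $\{\varrho<t<1\}$ with boundary values $\phi$ and $0$. For every $\phi$ and every large $K$ there is $g$ with
\[
\|g\|_{C^{1,1/2}}\leq K^C\|\phi\|_\infty,\qquad|\cH(\phi+g)|\leq e^{-cK}\|\phi\|_\infty\ \text{ for }t\geq1/4 .
\]
\end{lemma}

\begin{proof}
Let $\|\phi\|_\infty=1$. Take a cutoff $\chi(t)$ which equals $1$ for $t\leq\varrho+1/K$ and $0$ for $t\geq\varrho+2/K$. Then $f:=\diver(B\nabla(\chi\cH\phi))$ is supported between these levels and $|f|\leq CK^2$. We extend it by zero.

For large $K$, Lemma~\ref{lem_carl} remains true with the additional weight $\exp(-2\sqrt{1+|x'-x_0'|^2})$, since the commutators are absorbed. Split $f$ into pieces of unit width, compatibly with the periods. Solve for each piece by duality, with $x_0'$ in its support, and sum. This gives a periodic solution of $\diver(B\nabla z)=-f$ in $\{-1<t<2\}$. By local estimates at scale $1/K$,
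\[
|z|\leq K^C\exp\big(K(e^{-\beta t}-e^{-\beta\varrho})\big)\qquad\text{for }-1/2\leq t\leq3/2 .
\]
Since $f=0$ for $|t-\varrho|<1/K$, the trace $g:=z|_{t=\varrho}$ satisfies $\|g\|_{C^{1,1/2}}\leq K^C$. By the maximum principle, $\cH(\phi+g)$ differs from $\chi\cH\phi+z$ by at most $\sup_{t=1}|z|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro_exch}]
The set $\mathcal B$ of periodic $g$ with $\|g\|_{C^{1,1/2}}\leq\delta^{1/2}$ is convex, and compact in $C^1$. Let $\varrho=\delta^{1/8}$. For $g\in\mathcal B$, Lemma~\ref{lem_inner} shows that $w_g:=u_g-u_2=O(\delta^{1/2})$ for $t\geq0$. By Lemma~\ref{lem_reg} at scale $\varrho$, we have $\|w_g\|_{C^2}\leq C\delta^{1/4}$ in $\{\varrho\leq t\leq1\}$. There $w_g$ solves a linear equation $\diver(B_g\nabla w_g)=0$, where $B_g$ is $\int_0^1D\ba(\nabla u_2+s\nabla w_g)\dd s$ written in coordinates. Extended constantly in $t$, this matrix satisfies the assumptions of Lemma~\ref{lem_outer} uniformly in $g$. Denote the solution operator by $\cH_g$. Then
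\[
w_g=\cH_g(\phi_g+g),\qquad\phi_g:=w_g|_{t=\varrho}-g,
\]
and $\|\phi_g\|_\infty\leq\delta+C(\varrho+d)\delta^{1/2}\leq C\delta^{5/8}$. By Lemma~\ref{lem_outer} with $K=T$ and by \eqref{scales}, the convex set
\[
\mathcal S(g):=\{\tilde g\in\mathcal B:\ |\cH_g(\phi_g+\tilde g)|\leq e^{-cT}\text{ for }t\geq1/4\}
\]
is nonempty. By uniqueness and compactness, $B_g$ and $\phi_g$ depend continuously on $g$, so $\mathcal S$ has a closed graph. The Kakutani--Fan fixed point theorem \cite{Fan} gives $g\in\mathcal S(g)$. For $u:=u_g$ this means that $|u-u_2|\leq e^{-cT}$ for $t\geq1/4$. Lemmas~\ref{lem_inner} and~\ref{lem_reg} give the remaining assertions.
\end{proof}

\section{Construction of the counterexamples}\label{sec_constr}

We first construct orthogonal nets which contain a very long curve.

\begin{lemma}\label{lem_net}
For every $\vge_1>0$ there is $J>1$ such that for all integers $m\geq2$ there is a smooth diffeomorphism $G=G(s,\tau)$ of $\R^2$ with the following properties.
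\begin{enumerate}
\item[(a)] $G-\mathrm{id}$ is $2\pi$-periodic in $s$ and vanishes for $|\tau|\geq1$, and $G_s\perp G_\tau$.
\item[(b)] Both $|G_s|$ and $|G_\tau|$ lie between $(1-\vge_1)J^{i(\tau)}$ and $(1+\vge_1)J^{i(\tau)}$, where $0\leq i(\tau)\leq m$ and $i(0)=m$.
\item[(c)] The derivatives of order $k$ of $G^{\pm1}$ are bounded by $\exp(C_km^2\log m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $w=s+\ii\tau$. For small $\sigma>0$ let
\[
\gamma(w):=J\int_0^we^{\ii\sigma\sin z}\dd z,\qquad\frac1J:=\frac1{2\pi}\int_0^{2\pi}\cos(\sigma\sin s)\dd s<1 .
\]
Then $\gamma(w)-w$ is periodic, and $|\gamma'|=Je^{O(\sigma|\tau|)}$ for $|\tau|\leq1$. Put $\tilde P=w+\chi(\tau)(\gamma(w)-w)$, where $\chi=1$ for $|\tau|\leq1/2$ and $\chi=0$ for $|\tau|\geq3/4$. Let $Y(s,\tau)$ solve
\[
Y_s=-\frac{\langle\tilde P_s,\tilde P_\tau\rangle}{|\tilde P_\tau|^2}(s,Y),\qquad Y(0,\tau)=\tau .
\]
Since $\tilde P(-\bar w)=-\overline{\tilde P(w)}$, the right-hand side is odd and periodic in $s$. So $Y$ is even about $s=0$ and about $s=\pi$, and hence periodic. The map $P(s,\tau):=\tilde P(s,Y(s,\tau))$ satisfies (a) and $DP=I+O(\sigma)$, and it equals $\gamma$ for $|\tau|\leq1/2$.

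Let $P_i(w):=m^{-i}P(m^iw)$ and $G:=P_0\circ P_1\circ\dots\circ P_m$. For $|\tau|\leq1$ let $i=i(\tau)$ be the largest $i\leq m$ with $|\tau|\leq m^{-i}$. At $(s,\tau)$, the factors $P_l$ with $l>i$ act as the identity. The factors with $l<i$ are evaluated in $\{|\operatorname{Im}w|\leq m^{-l-1}\}$, where they are conformal with stretch $Je^{O(\sigma/m)}$. This gives (a), and (b) for small $\sigma$. The chain rule gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to treat $n=4$, since we may add variables on which nothing depends. We work on $\T^3\times\R$ with the flat metric and with indices $j\geq j_0$.

\medskip
{\em The waves.} Let $i_j\in\{1,2\}$ have the parity of $j$. Take $G$ from Lemma~\ref{lem_net} with $m=\lfloor j^{1/4}\rfloor$ and $\vge_1=\vge_0/10$. Scale it by the factor $j^{-3}$, and let it act in the variables $(x_{i_j},x_4+1/j)$. This defines a diffeomorphism $G_j$ of $\T^3\times\R$ which is the identity outside $\{|x_4+1/j|\leq j^{-3}\}$. These slabs are disjoint. By Lemma~\ref{lem_net}(c), the derivatives of $G_j^{\pm1}$ are $e^{o(j)}$, that is, $O^*(1)$. Let
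\[
\Sigma_j:=G_j(\{x_4=-1/j\}).
\]

Between $\Sigma_j$ and $\Sigma_{j+1}$ we use $G_j\circ G_{j+1}$ as a coordinate map. We let $z_1,z_2,z_3,\tau$ correspond to $x_{i_j},x_{i_{j+1}},x_3,x_4$. In the slab of $G_{j+1}$ we reparametrize $\tau$ by arclength along the curve $z=0$. The flat metric then has the form required in Proposition~\ref{pro_mod}. Indeed, in the slab of $G_j$ we have $H_0=|G_\tau|$, $H_1=|G_s|$, $H_2=1$. In the slab of $G_{j+1}$ we have $H_0=|G_\tau|/|G_\tau(0,\cdot)|$, $H_1=1$, $H_2=|G_s|$. The hypersurfaces $\Sigma_j$ and $\Sigma_{j+1}$ are level sets $\tau=\tau_\mp$, with $cj^{-2}\leq\tau_+-\tau_-\leq e^{o(j)}$.

Let $u_j,E_j$ be given by Proposition~\ref{pro_mod}. The wavelength of $u_j$ is comparable to $h_jJ^m$ on $\Sigma_j$ and to $h_j$ on $\Sigma_{j+1}$. We multiply the pairs $(u_j,E_j)$ successively by constants so that
\[
E_{j-1}/h_{j-1}=E_j/(h_jJ^m)=:g_j\qquad\text{on }\Sigma_j .
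\]
By Proposition~\ref{pro_mod}(a),
\begin{equation}\label{decay}
g_{j+1}\leq g_j\exp(-c2^j/j^2).
\end{equation}

\medskip
{\em Joining the waves.} The hypersurface $\Sigma_j$ is a cylinder over a curve, so it is intrinsically flat. Near it we use Fermi coordinates, with $h_jJ^m$ as the unit of length and $g_j$ as the unit for gradients. The metric then differs from the Euclidean one by $O^*(h_j)$. The functions $u_{j-1}$ and $u_j$ satisfy the bounds required of $u_1$ and $u_2$ in Proposition~\ref{pro_exch}, with
\[
\kappa=h_{j-1}/(h_jJ^m)=2J^{-m},
\]
as long as $T\leq j^2$. Choose $T=T_j\leq j^2$ with $T_j/j\to\infty$ so slowly that the relative errors in Proposition~\ref{pro_mod}(c) are $O(e^{-MT_j})$ for all $k$ and $M$. Then \eqref{scales} holds.

Linearize $\cN$ at $u_{j-1}$ in $\{|t|\leq2d\}$, or at $u_j$ in $\{|t|\leq2\}$. By the maximum principle and Schauder estimates, the Dirichlet problem has an inverse of norm at most $e^{C_kT}$ in $C^{k,1/2}$. So the contraction principle turns both functions into $p$-harmonic ones in these slabs, with changes which are $O(e^{-MT})$ in every $C^k$, for all $M$. We apply Proposition~\ref{pro_exch}. Using cutoffs in $t$, we join the resulting function to $u_{j-1}$ in $\{-3d/4\leq t\leq-d/2\}$ and to $u_j$ in $\{1/2\leq t\leq3/4\}$.

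This defines a function $u$ on $\{-1/(2j_0)\leq x_4<0\}$, and we put $u=0$ for $x_4\geq0$. By \eqref{decay} and interior gradient estimates, $u$ and $\nabla u$ tend to zero as $x_4\uparrow0$. Thus $u\in C^1$. Moreover, $u$ does not vanish identically in any neighborhood of the origin.

Let $R_j$ be a slightly enlarged copy of the region where $u_j$ is used, including the two cutoff zones. The residual $f:=\Delta_pu$ vanishes outside the sets $R_j$ and near their boundaries. In $R_j$ the function $u$ is smooth and satisfies Proposition~\ref{pro_mod}(b). Since $T_j/j\to\infty$,
\begin{equation}\label{resid}
|\nabla^kf|\leq C_{k,M}2^{-Mj}E_j^{p-1}\quad\text{in }R_j,\qquad\text{for all }k,M .
\end{equation}

\medskip
{\em Proof of} (a). The sets $R_j$ and the functions $E_j$ are invariant under translations of $x_3$. For $|x_3|\leq1$ let
\[
Y:=-\Big(\int_0^{x_3}f\dd x_3\Big)\partial_{x_3}.
\]
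Then $\ba(\nabla u)+Y$ is divergence free. Write $Y/|\nabla u|^{p-1}=y_0\nu+y'$, where $\nu=\nabla u/|\nabla u|$ and $y'\perp\nu$. By \eqref{resid}, $y_0$ and $y'$ are negligible in $R_j$. With $s:=(1+y_0)^{2/p}$, put
\[
A:=s\,\nu\otimes\nu+s^{1-p/2}(\nu\otimes y'+y'\otimes\nu)+\tilde s\,(I-\nu\otimes\nu)\qquad\text{in }R_j,
\]
where $\tilde s$ is the solution near $1$ of $\det A=1$. Put $A=I$ elsewhere. Then
\[
|\nabla u|_A^{p-2}A\nabla u=\ba(\nabla u)+Y .
\]
This field is continuous and vanishes for $x_4\geq0$, so $Q'_{A,0}(u)=0$ also across $\{x_4=0\}$. Since $A-I$ is negligible in $R_j$, the matrix $A$ is smooth.

\medskip
{\em Proof of} (b). We modify $u$ in each $R_j$ so that the residual vanishes to infinite order on $\{u=0\}$. Let $u^{(0)}=u$. If $\Delta_pu^{(l)}=u^lf_l$ with $f_l$ smooth, put
\[
u^{(l+1)}:=u^{(l)}+c_lu^{l+2},\qquad c_l:=-\frac{f_l}{(l+1)(l+2)(p-1)|\nabla u|^p}.
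\]
Then $\Delta_pu^{(l+1)}=u^{l+1}f_{l+1}$ with $f_{l+1}$ smooth. All $c_l$ are supported in the support of $f$. For fixed $l$, after local normalization by $E_j$, they are negligible.

Let $l_j\to\infty$ slowly. We add the terms with $l\leq l_j$ as they are. As in Borel's lemma, we multiply the later terms by cutoffs $\chi(u/\epsilon_l)$, with $\epsilon_l$ so small that the series converges in $C^\infty$ and its tail is at most $2^{-j^2}\min_{R_j} E_j$ in $C^{l_j}$. The sum $\tilde u$ satisfies $\tilde u/u=1+\text{negligible}$. Moreover, $\Delta_p\tilde u$ obeys \eqref{resid} and vanishes to infinite order on the zero set of $\tilde u$ in $R_j$, where $\nabla\tilde u\neq0$. By Taylor's formula,
\[
V:=\frac{\Delta_p\tilde u}{|\tilde u|^{p-2}\tilde u}
\]
is smooth and negligible in $R_j$. Extended by zero, it is smooth, and $Q'_{I,V}(\tilde u)=0$ as in (a).

\medskip
In both cases we dilate the ball of radius $1/(2j_0)$ about the origin to $\Omega$. For large $j_0$, the norms $\|A-I\|_{C^k}$ and $\|V\|_{C^k}$ are less than $\vge$.
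\end{proof}

\section{Applications \& open questions}\label{sec_appl}

\subsection{Zeros of Hardy weights}
We return to the question raised in the introduction.

\begin{corollary}
Let $p\neq2$ and $n\geq4$. There are a smooth positive definite $A$ and a nonconstant positive solution $v$ of $Q'_{A,0}(v)=0$ in the unit ball such that the Hardy weight
\[
W=\Big(\frac{p-1}p\Big)^p\,\frac{|\nabla v|_A^p}{v^p}
\]
of the supersolution construction vanishes on half of the ball.
\end{corollary}

\begin{proof}
Take $v=u+2\|u\|_\infty$ with $u$ from Theorem~\ref{main}(a).
\end{proof}

\subsection{The Euclidean $p$-Laplacian}
Let $u$ be harmonic in $\R^4$ and periodic in the first three variables, and let $M(t):=\max|u(\cdot,t)|$. The $L^2$-means of $u$ are log-convex in $t$, so the exponential decay rate of $M$ cannot increase from $t=-\infty$ to $t=\infty$. This fails for all other $p$, with no perturbation of the coefficients.

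\begin{corollary}
For every $p\neq2$ there are $0<\lambda<\lambda'$ and a smooth $p$-harmonic function in $\R^4$, without critical points and periodic with respect to a lattice in the first three variables, such that
\[
c\min\big(e^{-\lambda t},e^{-\lambda't}\big)\leq M(t)\leq C\min\big(e^{-\lambda t},e^{-\lambda't}\big)\qquad\text{for all }t\in\R .
\]
\end{corollary}

\begin{proof}
Use \eqref{ansatz} with the front of Proposition~\ref{pro_fronts} which leads from the smaller rate to the larger one.
\end{proof}

\subsection{Open questions}

\begin{problems} Two questions remain.
\begin{enumerate}
\item Does Theorem~\ref{main} hold for $n=3$ and every $p\neq2$?
\item Does the Euclidean $p$-Laplacian have the unique continuation property for $n\geq3$?
\end{enumerate}
\end{problems}

{\bf Discussion:} In dimension three the vectors $\eta_1,\eta_2$ are collinear. Then $B_{12},B_{21}\leq1/3$, and the connections of Section~\ref{sec_fronts} are not available. Concerning the second question, Theorem~\ref{main} shows that for $n\geq4$ a proof of unique continuation cannot be stable under small smooth perturbations of the metric or of the potential, as the Carleman and frequency methods are for $p=2$. A counterexample along our lines would require removing the errors \eqref{resid} exactly, and we do not know how to do this.

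\end{document}
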